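\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\Sp{\mathbb{S}^{d-1}}
\def\cE{\mathcal{E}}
\def\cG{\mathcal{G}}
\def\cN{\mathcal{N}}
\def\sU{\mathsf{U}}
\def\sH{\mathsf{H}}
\def\1{\mathbf{1}}
\def\d{{\rm d}}
\def\eps{\varepsilon}

\title{Limit shape and large deviations for long-range\\ first-passage percolation at the critical exponent $2d+1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study long-range first-passage percolation on $\Z^d$ with exponential passage times whose rates decay like $|z|^{-2d-1}$. This exponent separates linear from superlinear growth, and Chatterjee and Dey [Comm. Pure Appl. Math. 69 (2016)] left its growth rate open. We prove that the ball of radius $t$, divided by $t(\log t)^{(d+1)/2}$, converges to a deterministic convex body, almost surely if $d\ge2$ and in probability if $d=1$. Up to a factor depending only on $d$, this body solves an explicit $L_p$ Minkowski problem with $p=d+2$. For isotropic rates it is a Euclidean ball. We also find the exact upper deviation probabilities of the maximal displacement.
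\end{abstract}

\section{Introduction}

\subsection{Model and notation}

Let $d\ge1$ and let $r:\Z^d\setminus\{0\}\to(0,\infty)$ be summable. At time $0$ only the origin is occupied. Each occupied site $x$ occupies each other site $y$ at rate $r(y-x)$, and occupied sites stay occupied. We construct this process by giving every ordered pair $e=(x,y)$ of distinct sites, called an edge, an independent exponential variable $\omega_e$ of rate $r(y-x)$. The passage time of a path $\pi$ is $W(\pi):=\sum_{e\in\pi}\omega_e$, and $T(x,y)$ is the infimum of $W$ over all paths from $x$ to $y$. The occupied set at time $t$ is
$$B_t:=\{x\in\Z^d:T(0,x)\le t\}.$$
The mean number of self-avoiding paths from $0$ with $W\le t$ is at most $\exp\{t\sum_zr(z)\}$. So $B_t$ is finite and the infimum is attained. If $r$ is symmetric, attaching the variables to unordered pairs gives the same Markov chain $\{B_t,t\ge0\}$. Our theorems therefore cover the undirected model as well.

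Suppose that $r(z)$ decays like $|z|^{-\alpha}$. Mollison \cite{Mo} proved linear growth for $d=1$ and $\alpha>3$. Chatterjee and Dey \cite{CD} identified the growth regimes in every dimension. In particular, the diameter of $B_t$ is $t^{1/(\alpha-2d)+o(1)}$ for $2d<\alpha<2d+1$, while $B_t/t$ converges to a convex body, which is not known explicitly, for $\alpha>2d+1$. Hallatschek and Fisher \cite{HF} studied the superlinear regimes as a model of evolutionary spread. Recently, Chatterjee, Dey and Kim \cite{CDK} added random vertex weights, and Chatterjee and Dey \cite{CD2} found the fluctuations in the one-dimensional linear regime.

For $\alpha=2d+1$, it is noted in \cite{CD} that monotonicity gives $T(0,x)=|x|^{1+o(1)}$, and the exact growth rate is left open there. This is the case treated here. We write $|\cdot|$ for the Euclidean norm and work under the following condition.

\begin{assumption}\label{assum}
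There is a continuous function $a:\Sp\to(0,\infty)$ such that $r(z)/\tilde r(z)\to1$ as $|z|\to\infty$, where $\tilde r(z):=a(z/|z|)|z|^{-2d-1}$.
\end{assumption}

The rates $r(z)=|z|_1^{-2d-1}$ of \cite{CD} satisfy Assumption \ref{assum}. Our results involve a convex body $K$, which depends on $a$, and a constant $\kappa$, which depends only on $d$.

To define $K$, put
$$A(p):=\frac1{d(d+1)}\int_{\Sp}a(\nu)\big((p\cdot\nu)^+\big)^{d+1}\d\nu,\qquad p\in\R^d,$$
where $\d\nu$ is surface measure (counting measure if $d=1$). Let $K$ be the convex body whose support function $h>0$ solves
\begin{equation}\label{MA}
\det(\nabla^2h+h\,{\rm Id})=\frac{h^{d+1}}{A^2}\qquad\text{on }\Sp .
\end{equation}
For $d\ge2$ this is an $L_p$ Minkowski problem with $p=d+2$. It has a unique solution by a theorem of Chou and Wang \cite{CW}, which is stated in the Appendix. For $d=1$ the determinant is read as $1$, so $K=[-a(-1)/2,a(1)/2]$. Let $\|x\|:=\inf\{c>0:x\in cK\}$. This gauge is subadditive but need not be symmetric. The maximal displacement is
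$$R_t:=\max_{x\in B_t}\|x\|.$$

To define $\kappa$, consider points $(s,\xi,g)\in\R\times\R^{d-1}\times\R$, and call $g$ the \emph{gain} of the point. A \emph{chain of duration $S$} is a finite, possibly empty, set $\sigma$ of points $(s_i,\xi_i,g_i)$ with $0<s_1<\dots<s_n<S$. Its energy is
\begin{equation}\label{energy}
\cE_S(\sigma):=\sum_{i=0}^n\frac{|\xi_{i+1}-\xi_i|^2}{2(s_{i+1}-s_i)},\qquad (s_0,\xi_0):=(0,0),\quad(s_{n+1},\xi_{n+1}):=(S,0).
\end{equation}
By convexity, deleting a point does not increase the energy. A \emph{Poisson process with density $m(g)$} means one with intensity $m(g)\,\d s\,\d\xi\,\d g$. For $L\ge1$, take such a process with density $d\,g^{-d-1}\1_{\{1/L<g\le1\}}$ and let
$$f(L):=\E\max\Big\{\sum_ig_i:\ \sigma\text{ is a chain of duration $1$ in this process},\ \cE_1(\sigma)\le1\Big\}.$$
Finally, put
$$\zeta:=\frac{d-1}{2d},\qquad \chi(x):=\sup_{b>0}(xb^\zeta-b)=\chi(1)\,x^{2d/(d+1)},\qquad V_\beta(t):=\Big(\frac{2\beta\log t}{d+1}\Big)^{(d+1)/2}$$
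for $x\ge0$, $\beta>0$ and $t>1$.

\subsection{Main results}

We begin with the constant.

\begin{proposition}\label{prop:kappa}
The limit $\kappa:=\lim_{L\to\infty}\chi(f(L))/\log L$ exists and lies in $(0,\infty)$.
\end{proposition}

For $d=1$ we have $f(L)=\log L$ and $\kappa=1$. We have no closed formula for $\kappa$ when $d\ge2$. Set
$$\rho(t):=tV_\kappa(t)=\Big(\frac{2\kappa}{d+1}\Big)^{(d+1)/2}t\,(\log t)^{(d+1)/2}.$$

\begin{theorem}\label{thm:shape}
Let $\delta\in(0,1)$ and consider the inclusions
\begin{equation}\label{shape}
\big((1-\delta)\rho(t)K\big)\cap\Z^d\subset B_t\subset(1+\delta)\rho(t)K .
\end{equation}
\begin{itemize}
\item[(1)] If $d\ge2$, then almost surely \eqref{shape} holds for all large $t$. Consequently,
$$\lim_{|x|\to\infty}\frac{V_\kappa(|x|)\,T(0,x)}{\|x\|}=1\qquad\text{a.s.}$$
\item[(2)] If $d=1$, then \eqref{shape} holds with probability tending to $1$. Almost surely, the first inclusion holds for all large $t$, but $\limsup_{t\to\infty}R_t/\rho(t)=\infty$.
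\end{itemize}
\end{theorem}

\begin{theorem}\label{thm:ld}
For every $d\ge1$ and $\Lambda>1$,
$$\lim_{t\to\infty}V_\kappa(t)\,\P\big(R_t>\Lambda\rho(t)\big)=\int_{\R^d}\int_{\R^d}\big(1-\|x\|-(\Lambda-\|y\|)^+\big)^+\,\tilde r(y-x)\,\d x\,\d y\in(0,\infty).$$
\end{theorem}

\begin{remark}
(1) If $a$ is constant, then $h\equiv A$ solves \eqref{MA}. So the limit shape of this lattice model is exactly a Euclidean ball.

(2) For $d=2$, equation \eqref{MA} reads $h''+h=h^3/A^2$. If $r(z)=|z|_1^{-5}$, then $K$ is not a disc. Indeed, $(|\cos\varphi|+|\sin\varphi|)^{-5}$ and $((\cos\varphi)^+)^3$ both have a positive $\cos4\varphi$ Fourier coefficient, so $A$ is not constant.

(3) The probabilities in Theorem \ref{thm:ld} are summable along geometric sequences of times exactly when $d\ge2$. This accounts for the two cases of Theorem \ref{thm:shape}.
\end{remark}

The last step of the proofs uses the ``one big jump'' method which Luo, Ren, Song and Zhang \cite{LRSZ} used for the extremes of branching L\'evy processes, and which goes back to Durrett \cite{Du}. One replaces the particle system by the point process of its big jumps, derives deviation probabilities from that process, and passes to almost sure statements by the Borel--Cantelli lemmas. Section 5 follows this plan.

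In the branching model, the motion between the big jumps is negligible. Here it gives the main term, and Sections 2--4 estimate it scale by scale. Suppose that the edges of length at most $\ell$ produce a speed $v$. Seen from a fixed direction, the edges with lengths in $(\ell,N\ell]$ form a sparse Poisson process of gains, and a path pays a quadratic price for each detour it makes to collect them. The resulting relative increase in speed is about $\kappa v^{-2/(d+1)}\log N$, which gives the power of the logarithm. The price of a detour depends on the curvature of the current shape, and \eqref{MA} says that the relative increase is the same in all directions.

The chain model is a weighted form of the models of Bakhtin, Cator and Khanin \cite{BCK} and of Berger and Torri \cite{BT}. For directed last-passage percolation with critical tails, Ganguly, Ginsburg and Nam \cite{GGN} proved a logarithmic lower bound, and Baslingker, Spivak and Vir\'ag \cite{BSV} found the order up to constants. The latter paper also builds paths scale by scale with a penalty for each point, and bounds partition functions with a temperature that changes with the scale. These devices are close to our Lemmas \ref{lem:upstep} and \ref{lem:lowstep}. Otto, Palmieri and Wagner \cite{OPW} proved an analogue of Proposition \ref{prop:kappa} for a Brownian potential. The time saved by a single long edge also drives the stable limits of \cite{CD2}, and the integral in Theorem \ref{thm:ld} is akin to the source--funnel integral of \cite{HF}. Section 4 combines a path decomposition in the style of Hammersley \cite{Ha} with fractional moments, as used for pinning models in \cite{DGLT}.

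\section{The point process of big jumps}

The \emph{length} of an edge $(x,y)$ is $\|y-x\|$. Let $T_\ell$ be the passage time when only edges of length at most $\ell$ are allowed. We always take $\ell\ge1$ so large that the nearest-neighbour edges are allowed. In Sections 2--4, unless stated otherwise, the positive constants $c,C,C_i$ depend only on $d$ and $r$, and $C_\eta$ may also depend on $\eta$.

We need the following form of the van den Berg--Kesten inequality \cite{BK}.

\begin{lemma}\label{lem:BK}
For families of paths $\Gamma_1,\dots,\Gamma_n$ and $\theta>0$,
$$\E\sup\big\{e^{-\theta\sum_iW(\pi_i)}:\pi_i\in\Gamma_i\text{ pairwise edge-disjoint}\big\}\le\prod_{i=1}^n\E\sup_{\pi\in\Gamma_i}e^{-\theta W(\pi)}.$$
\end{lemma}

\begin{proof}
By monotone convergence we may take the families finite. For one edge $e$ at a time, replace $\omega_e$ by independent copies $\omega_e^1,\dots,\omega_e^n$, where $\pi_i$ reads $\omega_e^i$. Given the other variables, this changes the supremum from $\max_iF_i(\omega_e)$ to $\max_iF_i(\omega_e^i)$. Here $F_i$ is the supremum over the disjoint tuples in which no path other than $\pi_i$ uses $e$. Each $F_i$ is non-increasing, so
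$$\P\big(\max_iF_i(\omega_e)\le x\big)=\min_i\P(F_i(\omega_e)\le x)\ge\P\big(\max_iF_i(\omega_e^i)\le x\big).$$
Thus the expectation does not decrease. Once all edges have been treated, drop the disjointness constraint.
\end{proof}

\subsection{Rescaling the jumps}

Equation \eqref{MA} enters only through the next lemma, which is proved in the Appendix.

\begin{lemma}\label{lem:geo}
For $u\in\partial K$, let $p$ be the gradient of $\|\cdot\|$ at $u$, so that $p\cdot u=1$ and $p\cdot x\le\|x\|$ for all $x$. There is a linear bijection $P:\R^{d-1}\to p^\perp$ such that $J:=|\det(u,P)|$ and
$$Q_\eps(s,\xi):=\eps^{-1}\big(\|su+\sqrt\eps P\xi\|-s\big)$$
have the following properties.
\begin{itemize}
\item[(1)] $JA(p)=1$. The matrix $(u,P)$ and its inverse are bounded uniformly in $u$.
\item[(2)] As $\eps\to0$, $Q_\eps(s,\xi)\to|\xi|^2/(2s)$, uniformly in $u$ and locally uniformly on $\{s>0\}$.
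\item[(3)] $Q_\eps(s,\xi)\ge\max\{s^-/\eps,\ c(|\xi|-|s|)\}$ for $\eps\le1$.
\end{itemize}
\end{lemma}

Fix a scale $\ell$, a speed $v\ge1$, a ratio $N\ge2$ and a direction $u\in\partial K$. Throughout Sections 2--4,
$$\eps:=v^{-2/(d+1)}.$$
Define a linear map $\Phi(x)=(s,\xi)$ by $x=\ell(\eps^{-1}su+\eps^{-1/2}P\xi)$. Then
\begin{equation}\label{Phi}
s=\eps\,p\cdot x/\ell,\qquad Q_\eps(\Phi x)=(\|x\|-p\cdot x)/\ell,\qquad|\det\Phi^{-1}|=Jv\ell^d .
\end{equation}
An edge $e=(x,y)$ with length in $(\ell,N\ell]$ is called a \emph{jump}, and its gain is
$$g(e):=\big(p\cdot(y-x)-v\omega_e\big)/\ell .$$
For jumps $e_i=(x_i,y_i)$, $1\le i\le n$, with $y_0:=0$ and $x_{n+1}:=x$, we get from \eqref{Phi} that
\begin{equation}\label{key}
\frac1\ell\Big(\sum_{i=0}^n\|x_{i+1}-y_i\|+v\sum_{i=1}^n\omega_{e_i}\Big)=\frac{p\cdot x}\ell+\sum_{i=0}^nQ_\eps\big(\Phi(x_{i+1}-y_i)\big)-\sum_{i=1}^ng(e_i).
\end{equation}

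For each jump $e=(x,x+z)$, realize $\omega_e$ as the first point of a Poisson process of rate $r(z)$ on $(0,\infty)$. For every point $\omega$ of that process, take an independent uniform variable $U\in[0,1)^d$ and record
$$\big(\Phi(x+U),\ (p\cdot z-v\omega)/\ell\big).$$
By \eqref{Phi}, the recorded points form a Poisson process $\Pi$, independent of $T_\ell$, with density
$$m(g)=J\ell^{d+1}\sum_{z:\ \ell<\|z\|\le N\ell,\ p\cdot z>g\ell}r(z).$$
Clearly $m\le C_0$, and $m(g)=0$ for $g\ge N$. If $g>1$, then $p\cdot z>g\ell$ already implies $\|z\|>\ell$. Polar coordinates give $\int_{p\cdot z>g}\tilde r(z)\,\d z=d\,A(p)g^{-d-1}$. Since $JA(p)=1$, a Riemann sum approximation shows that, for each $\eta\in(0,1)$ and all large $\ell$, uniformly in $u$,
\begin{equation}\label{density}
(1-\eta/2)\,d\,g^{-d-1}-CN^{-d-1}\le m(g)\le(1+\eta)\,d\,g^{-d-1},\qquad g>1.
\end{equation}

To treat jumps as points, we allow for a small shift. Choose $C_1$ so that $|z|+4\sqrt d\le C_1N\ell$ whenever $\|z\|\le N\ell$. Let $Q^+_\eps(w)$ and $Q^-_\eps(w)$ be the supremum and the infimum of $Q_\eps(w+\Phi z)$ over $u\in\partial K$ and $z\in\R^d$ with $|z|\le C_1N\ell$. These functions are non-negative and do not depend on $\ell$ or $u$. The shifts $\Phi z$ tend to $0$ uniformly as $\eps\to0$. Hence, for fixed $N$,
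\begin{equation}\label{Qlim}
\lim_{\eps\to0}Q_\eps^\pm(s,\xi)=\begin{cases}|\xi|^2/(2s),&s>0,\\ \infty,&s<0.\end{cases}
\end{equation}
By \eqref{Phi}, such a shift changes $Q_\eps$ by at most $CN$. Averaging the two bounds in Lemma \ref{lem:geo}(3), we find that for every $D>0$ and all $\eps$ small enough in terms of $D$,
\begin{equation}\label{Qlow}
Q^-_\eps(s,\xi)\ge Q_*(s,\xi):=c|\xi|-s+Ds^--CN .
\end{equation}

\subsection{Estimates for chains}

Gaussian integration gives, for $b_1,b_2>0$,
\begin{equation}\label{gauss}
\int_0^\infty\int_{\R^{d-1}}e^{-b_1s-b_2|\xi|^2/(2s)}\,\d\xi\,\d s=C\,b_1^{-(d+1)/2}b_2^{-(d-1)/2}.
\end{equation}

\begin{lemma}\label{lem:chain}
Take a Poisson process with density $\lambda d\,g^{-d-1}\1_{\{1<g\le N\}}$. Let $G$ be the largest total gain of a chain of duration $S$ with energy at most $bS$.
\begin{itemize}
\item[(1)] If $N=\lambda^{1/d}Sb^\zeta$, then $\E G=Nf(N)$.
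\item[(2)] For any $N>1$ and $\theta>0$, $\E e^{\theta G}\le\exp\{N^{-1}(e^{\theta N}-1)\E G\}$.
\item[(3)] For $L'\ge L\ge1$, $f(L')\le f(L)+C+C\log(L'/L)$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Apply the map $(s,\xi,g)\mapsto(s/S,\ \xi/(S\sqrt b),\ g/N)$.

(2) We use the following theorem of Boucheron, Lugosi and Massart \cite{BLM}. Let $X\ge0$ be a function of finitely many independent variables, and let $X_i$ be a function of all of them but the $i$-th. If $0\le X-X_i\le1$ and $\sum_i(X-X_i)\le X$, then $\E e^{\theta X}\le\exp\{(e^\theta-1)\E X\}$.

Deleting a point lowers $G$ by at most its gain, and leaves $G$ unchanged unless the point belongs to a fixed optimal chain. So the theorem applies to $G/N$ when the points come from $n$ independent trials, each producing at most one point. Only points in a set of finite intensity affect $G$, and $G$ is at most $N$ times their number. Letting $n\to\infty$ in the binomial approximation of the Poisson process proves (2).

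(3) It suffices to show that $f(2L)\le f(L)+C$. The points with gains in $(1/(2L),1/L]$ have spatial intensity at most $(2L)^d$. By the Mecke formula and \eqref{gauss}, the mean number of chains of $n$ such points with duration $1$ and energy at most $1$ is at most $e^{2b}(CL^db^{-d})^n$ for every $b>0$. Choose $b$, a constant multiple of $L$, so that this bound equals $e^{2b-n}$. The largest possible $n$ then has mean at most $2b+2\le CL$. Each of these points contributes at most $1/L$.
\end{proof}

\section{Upper bound for $T_\ell$}

Fix $\eta\in(0,1)$. We say that $\sU(\ell,v)$ holds if
$$v\,\E T_\ell(0,x)\le\|x\|+\eta\ell\qquad\text{for all }x\in\Z^d .$$
A single big jump already shows that the speed is unbounded.

\begin{lemma}\label{lem:seed}
For each $v>0$, $\sU(\ell,v)$ holds for all large $\ell$.
\end{lemma}

\begin{proof}
Let $\mu$ be the maximum of $\inf_{\ell,n}\E T_\ell(0,n\mathbf e)/n$ over the $2d$ unit coordinate vectors $\mathbf e$. By subadditivity, for each $\delta>0$ there are $\ell_1$ and $C_\delta$ such that
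$$\E T_{\ell_1}(0,x)\le(\mu+\delta)|x|_1+C_\delta\qquad\text{for all }x.$$
So it is enough to show that $\mu=0$.

Suppose that $\mu>0$, and let $\mathbf e$ attain the maximum. For large $n$, the edges $(x,y)$ with $|x|_1\le n/8$ and $|y-n\mathbf e|_1\le n/8$ are independent of $T_{\ell_1}$ and have total rate at least $c/n$. With probability at least $q:=1-e^{-c\mu/4}$, one of them has weight at most $\mu n/4$. Using such an edge whenever it exists, we get for large $\ell$
$$\mu n\le\E T_\ell(0,n\mathbf e)\le(1-q/2)(\mu+\delta)n+2C_\delta .$$
Letting $n\to\infty$ and then $\delta\to0$ gives a contradiction.
\end{proof}

\begin{lemma}\label{lem:upstep}
Let $L\ge2$ and $0<k<\chi\big([(1-\eta)^2f(L)-2\eta]^+\big)$. Put $N:=C_2L(1+f(L))/\eta$, where $C_2\ge2$ is a large constant. There are $\ell_0$ and $v_0$ such that, for $\ell\ge\ell_0$ and $v\ge v_0$,
$$\sU(\ell,v)\quad\Longrightarrow\quad\sU\big(N\ell,\ v/(1-k\eps)\big).$$
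\end{lemma}

\begin{proof}
Choose $b>0$ with $k<b^\zeta((1-\eta)^2f(L)-2\eta)-b$, and define $S$ by $L=(1-\eta)^{1/d}Sb^\zeta$. Since $1\le Sb^\zeta\le L/(1-\eta)$,
\begin{equation}\label{kS}
kS<(1-\eta)Lf(L)-2\eta-bS .
\end{equation}

\textbf{Step 1.} Let $u\in\partial K$, and let $x\in\Z^d$ lie within Euclidean distance $2\sqrt d$ of $\ell\eps^{-1}Su$. By \eqref{density} and the choice of $N$, we can thin $\Pi$ to a Poisson process with density $(1-\eta)d\,g^{-d-1}\1_{\{1<g\le L\}}$. In that process, let $(w_i,g_i)_{1\le i\le n}$ be a chain of largest total gain among those with duration $S$ and energy at most $bS$. Its law does not depend on $\ell$, $v$ or $u$, and $\E\sum_ig_i=Lf(L)$ by Lemma \ref{lem:chain}(1). Put $w_0:=0$ and $w_{n+1}:=(S,0)$.

The $i$-th point was recorded by a jump $e_i$ with $g(e_i)\ge g_i>1$. We may go from $0$ to $x$ through these jumps, joining them by $T_\ell$-geodesics. We may also use no jump at all. Condition on all the variables attached to the jumps and apply $\sU(\ell,v)$ to each gap. By \eqref{key} and $\eta n\le\eta\sum_ig_i$,
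$$\frac v\ell\,\E T_{N\ell}(0,x)\le\frac{p\cdot x}\ell+\eta+\E\min\Big\{\sum_{i=0}^nQ_\eps^+(w_{i+1}-w_i)-(1-\eta)\sum_{i=1}^ng_i,\ \ Q^+_\eps(S,0)\Big\}.$$
The last expectation does not depend on $\ell$ or $u$, and the minimum is at most $1$ for small $\eps$. By \eqref{Qlim} and Fatou's lemma, the upper limit of this expectation as $\eps\to0$ is at most $bS-(1-\eta)Lf(L)$. Also, $p\cdot x/\ell\le S/\eps+\eta$ for large $\ell$. So \eqref{kS} gives, for large $\ell$ and $v$ and uniformly in $u$,
\begin{equation}\label{block}
v\,\E T_{N\ell}(0,x)\le(1-k\eps)\,\ell S/\eps .
\end{equation}

\textbf{Step 2.} For an arbitrary site $x\ne0$, take $u=x/\|x\|$. Round the points $j\ell\eps^{-1}Su$, for integers $0\le j\le\eps\|x\|/(\ell S)$, to the lattice. Apply \eqref{block} between consecutive points, and apply $\sU(\ell,v)$ from the last point to $x$. For large $\ell$ this gives
$$v\,\E T_{N\ell}(0,x)\le(1-k\eps)\|x\|+kS\ell+C+\eta\ell\le(1-k\eps)\|x\|+(Lf(L)+1)\ell .$$
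We may assume that $k\eps\le1/2$. Dividing by $1-k\eps$ and using $2(Lf(L)+1)\le\eta N$ proves the lemma.
\end{proof}

We record how such a step iterates. Let $k>0$, let $v_0$ be large, and put $v_{j+1}=v_j/(1-kv_j^{-2/(d+1)})$ and $\ell_j=N^j\ell_0$. Then $v_j\to\infty$, and $v_{j+1}^{2/(d+1)}-v_j^{2/(d+1)}\to2k/(d+1)$. Therefore
\begin{equation}\label{iterate}
v_j\sim V_{k/\log N}(\ell_j),\qquad j\to\infty .
\end{equation}

\begin{proposition}\label{prop:up}
There is $\kappa_*\in(0,\infty]$ with $\kappa_*\ge\limsup_{L\to\infty}\chi(f(L))/\log L$ such that, for each $\beta\in(0,\kappa_*)$ and all large $\ell$,
$$V_\beta(\ell)\,\E T_\ell(0,x)\le\|x\|+\ell\qquad\text{for all }x\in\Z^d .$$
\end{proposition}

\begin{proof}
Let $\kappa_*$ be the supremum of $k/\log N$ over the choices of $\eta,L,k$ allowed in Lemma \ref{lem:upstep}. It is positive because $f(2)>0$. By Lemma \ref{lem:chain}(3), $\log N\sim\log L$ as $L\to\infty$ with $\eta$ fixed. Letting $L\to\infty$ and then $\eta\to0$ gives the lower bound on $\kappa_*$.

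Given $\beta$, choose the parameters so that $k/\log N>\beta$. By Lemmas \ref{lem:seed} and \ref{lem:upstep}, $\sU(\ell_j,v_j)$ holds for all $j$ if $v_0$ and then $\ell_0$ are taken large. For $\ell_j\le\ell<\ell_{j+1}$ we have $T_\ell\le T_{\ell_j}$. Moreover, $V_\beta(\ell)\le v_j$ for large $j$ by \eqref{iterate}.
\end{proof}

\section{Lower deviation of $T_\ell$}

In this section $\eta\in(0,1/12]$, $N\ge4$ is real, and
$$S:=N(\log N)^2,\qquad\gamma:=2/N .$$
We say that $\sH(\ell,v)$ holds if
$$\E\exp\{-\eta vT_\ell(0,x)/\ell\}\le\exp\{-\eta\|x\|/\ell\}\qquad\text{for all }x\in\Z^d .$$

\subsection{A fractional moment estimate}

Let $\overline\Pi$ be a Poisson process on $\{s<2S\}$ with density
$$\overline m(g):=C_0\1_{\{g\le1\}}+(1+\eta)\,d\,g^{-d-1}\1_{\{1<g\le N\}}.$$
For large $\ell$, \eqref{density} lets us assume that $\overline\Pi$ contains $\Pi\cap\{s<2S\}$. For $s>S$, define
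$$Z(s,\xi):=\sum_\sigma\exp\Big\{\eta\Big(\sum_ig_i-\cE_{s,\xi}(\sigma)\Big)\Big\}.$$
The sum runs over all chains of duration $s$ in $\overline\Pi$, and $\cE_{s,\xi}$ is the energy \eqref{energy} with final point $(s,\xi)$.

\begin{lemma}\label{lem:frac}
With $k_0:=\chi\big((1+12\eta)f(S)\big)+C_\eta$, where $C_\eta$ is large enough, we have
$$\E\big[Z(s,\xi)^\gamma\big]\le C_\eta\exp\Big\{\gamma\eta\Big(k_0s-\frac{|\xi|^2}{2s}\Big)\Big\},\qquad s>S,\ \xi\in\R^{d-1}.$$
\end{lemma}

\begin{proof}
The shear $(s_i,\xi_i)\mapsto(s_i,\xi_i-s_i\xi/s)$ preserves the law of $\overline\Pi$ and lowers each energy by $|\xi|^2/(2s)$. So we may take $\xi=0$.

Put $s':=\min\{s,2S(1+1/\eta)\}$. Every chain in the sum satisfies $\cE_{s'}(\sigma)\le(1+\eta)\cE_s(\sigma)$. Indeed, if $s'<s$, then $s_n/(s'-s_n)\le\eta$, while the terms with $i<n$ in \eqref{energy} add up to at least $|\xi_n|^2/(2s_n)$.

For integers $j\ge1$, let $G_j$ be the largest total gain of a chain in $\overline\Pi\cap\{g>1\}$ with duration $s'$ and energy at most $(1+\eta)js'$. Since $g\le g\1_{\{g>1\}}+g\wedge1$, sorting the chains according to $\cE_s(\sigma)\in[(j-1)s',js')$ gives
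$$Z(s,0)\le Y\sup_{j\ge1}e^{\eta(G_j-(1-\eta)(j-1)s')},\qquad Y:=\sum_\sigma\exp\Big\{\eta\sum_i(g_i\wedge1)-\eta^2\cE_s(\sigma)\Big\}.$$
We have $\int e^{\eta(g\wedge1)}\overline m(g)\,\d g\le C_\eta$. By the Mecke formula and \eqref{gauss}, there is $b=b(\eta)$ such that
$$\E Y\le e^{bs}\sum_{n\ge0}\big(C_\eta b^{-(d+1)/2}\big)^n\le2e^{bs}.$$
Put $\lambda:=\gamma\eta/(1-\gamma)$, so that $2\eta\le\lambda N\le4\eta$. H\"older's inequality and Lemma \ref{lem:chain}(2) yield
\begin{equation}\label{holder}
\E\big[Z(s,0)^\gamma\big]\le(2e^{bs})^\gamma\Big(\sum_{j\ge1}\exp\big\{\lambda\big((1+4\eta)\E G_j-(1-\eta)(j-1)s'\big)\big\}\Big)^{1-\gamma}.
\end{equation}

Let $L_j:=(1+\eta)^{1/d+\zeta}s'j^\zeta$. Then $L_j\ge S\ge N$, and $1/d+\zeta\le1$. Adding points can only increase $G_j$, so parts (1) and (3) of Lemma \ref{lem:chain} give
$$\E G_j\le L_jf(L_j)\le(1+\eta)s'j^\zeta\big(f(S)+C_\eta+C\log j\big).$$
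Note that $\zeta<1$ and $(1+4\eta)(1+\eta)\le1+6\eta\le(1-3\eta)(1+12\eta)$. It follows that
\begin{align*}
(1+4\eta)\E G_j-(1-\eta)(j-1)s'&\le s'\big[(1+6\eta)j^\zeta f(S)-(1-3\eta)j+C_\eta-\eta j\big]\\
&\le s\big[\chi((1+12\eta)f(S))+C_\eta\big]-\eta js'.
\end{align*}
Finally, $\sum_je^{-\lambda\eta js'}\le C_\eta$ because $\lambda s'\ge2\eta$. Substitute these bounds in \eqref{holder} and absorb $b/\eta$ into the constant in $k_0$.
\end{proof}

\subsection{From one scale to the next}

\begin{lemma}\label{lem:lowstep}
There is $N_0(\eta)$ with the following property. Let $N\ge N_0(\eta)$ and $k:=k_0+1$. Then there are $\ell_0$ and $v_0$ such that, for $\ell\ge\ell_0$ and $v\ge v_0$,
$$\sH(\ell,v)\quad\Longrightarrow\quad\sH\big(N\ell,\ v/(1-k\eps)\big).$$
\end{lemma}

\begin{proof}
Fix $x_*\in\Z^d\setminus\{0\}$ and take $u=x_*/\|x_*\|$. None of the thresholds on $\ell$ and $v$ below depends on $x_*$. Assume that $k\eps\le1/2$ and put
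$$\theta:=\eta v/\ell,\qquad s(x):=\eps\,p\cdot x/\ell,\qquad\phi(x):=(1-k\eps)\,p\cdot x/\ell=p\cdot x/\ell-ks(x).$$
In this proof, paths use only edges of length at most $N\ell$. A path starting at $y$ is \emph{local} if each of its jumps starts at a site $x'$ with $s(x'-y)\le S+1$. Let $\tau(x)$ be the infimum of $W$ over the local paths from $0$ to $x$, and let
$$\psi(x):=e^{\gamma\eta\phi(x)}\,\E e^{-\gamma\theta\tau(x)} .$$

\textbf{Step 1.} Cut a self-avoiding path from $0$ to $x$ at the first jump that violates locality. Start again from the end of that jump, and repeat. This splits the path into $j\ge0$ cutting jumps and $j+1$ local paths, all edge-disjoint. Every local path but the last has a displacement $z$ with $s(z)>S+1$.

Sum over the possible cutting jumps and apply Lemma \ref{lem:BK}. An edge with displacement $z$ has $\E e^{-\gamma\theta\omega_e}\le r(z)/(\gamma\theta)$, and $\phi$ is linear. Hence
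\begin{equation}\label{renewal}
e^{\gamma\eta\phi(x)}\,\E e^{-\gamma\theta T_{N\ell}(0,x)}\le\big(\sup\psi\big)\sum_{j\ge0}(\Psi I)^j,
\end{equation}
where
$$\Psi:=\sum_{z:\,s(z)>S+1}\psi(z),\qquad I:=\sum_{\ell<\|z\|\le N\ell}\frac{r(z)}{\gamma\theta}\,e^{\gamma\eta\phi(z)}\le\frac{CN}{\eta v\ell^d}.$$
The last bound uses $\gamma\eta\phi(z)\le2\eta$.

\textbf{Step 2.} For $w=(s,\xi)\in\R^d$ define
$$Z_\eps(w):=\sum\exp\Big\{\eta\Big(\sum_{i=1}^ng_i-\sum_{i=0}^nQ^-_\eps(w_{i+1}-w_i)\Big)\Big\},\qquad w_0:=0,\quad w_{n+1}:=w.$$
The sum runs over $n\ge0$ and over all sequences of $n$ distinct points $(w_i,g_i)$ of $\overline\Pi$, in any order.

By loop erasure, only self-avoiding paths matter in $\tau(x)$. Such a path consists of distinct jumps $e_i=(x_i,y_i)$ with $s(x_i)\le S+1$, joined by edge-disjoint paths whose edges have length at most $\ell$. Let $\mathcal J$ be the $\sigma$-field generated by the weights of the jumps. Lemma \ref{lem:BK} and $\sH(\ell,v)$ give
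$$\E\big[e^{-\theta\tau(x)}\,\big|\,\mathcal J\big]\le\sum_{n\ge0}\ \sum_{e_1,\dots,e_n}\exp\Big\{-\frac\eta\ell\Big(\sum_{i=0}^n\|x_{i+1}-y_i\|+v\sum_{i=1}^n\omega_{e_i}\Big)\Big\}.$$
For small $\eps$, the first point recorded by each $e_i$ lies in $\{s<2S\}$, and hence in $\overline\Pi$. By \eqref{key}, the right side is thus at most $e^{-\eta p\cdot x/\ell}Z_\eps(w)$ for every $w=(s,\xi)$ in the cell $\Phi(x+[0,1)^d)$. On this cell, $|s-s(x)|\le C\eps$. By Jensen's inequality, for small $\eps$,
\begin{equation}\label{psi}
\psi(x)\le2e^{-\gamma\eta ks}\,\E\big[Z_\eps(s,\xi)^\gamma\big].
\end{equation}
Each cell has volume $(Jv\ell^d)^{-1}$. Therefore
\begin{equation}\label{PsiI}
\Psi I\le\frac{CN}\eta\int_S^\infty\int_{\R^{d-1}}e^{-\gamma\eta ks}\,\E\big[Z_\eps(s,\xi)^\gamma\big]\,\d\xi\,\d s .
\end{equation}
The right side does not depend on $\ell$ or $u$.

\textbf{Step 3.} We now let $\eps\to0$ with $\eta$ and $N$ fixed. Define $Z_*$ like $Z_\eps$, with $Q_*$ from \eqref{Qlow} in place of $Q^-_\eps$. Then $Z_\eps\le Z_*$ for small $\eps$. Write $w_{i+1}-w_i=(\Delta s_i,\Delta\xi_i)$. Since $\sum_{i<n}\Delta s_i<2S$, we have $\sum_{i<n}(\Delta s_i)^-\ge\frac12\sum_{i<n}|\Delta s_i|-S$. Together with the subadditivity of $|\xi|$ and $s^-$, this gives
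$$\sum_{i=0}^nQ_*(\Delta s_i,\Delta\xi_i)\ge\frac c2|\xi|-s+\frac D2s^--\frac{DS}2-CN+\sum_{i<n}\Big(\frac c2|\Delta\xi_i|+\frac D4|\Delta s_i|-CN\Big).$$
Also $\int e^{\eta g}\overline m(g)\,\d g<\infty$. So the Mecke formula yields
$$\E Z_*(s,\xi)\le C(\eta,N,D)\,e^{\eta(s-Ds^-/2-c|\xi|/2)}\sum_{n\ge0}\big(C(\eta,N)/D\big)^n .$$
Fix $D\ge2k$ so large that the series converges. Since $k>1$, the function $e^{-\gamma\eta ks}(\E Z_*(s,\xi))^\gamma$ is bounded on $\R^d$ and integrable on $\{s>S\}$. In particular, \eqref{psi} shows that $\sup\psi<\infty$.

Fix $(s,\xi)$ with $s>S$. Almost surely, the first coordinates of the points of $\overline\Pi$ differ from each other and from $0$ and $s$. By \eqref{Qlim}, a term of $Z_\eps(s,\xi)$ then tends to $0$ unless $0<s_1<\dots<s_n<s$. In that case it tends to the corresponding term of $Z(s,\xi)$. We apply dominated convergence to the sum, the expectation and the integral in turn. By Lemma \ref{lem:frac}, the right side of \eqref{PsiI} converges to a limit which is at most
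$$C_\eta N\int_S^\infty(Ns)^{(d-1)/2}e^{-2\eta s/N}\,\d s=C_\eta N^{d+1}\int_{(\log N)^2}^\infty s^{(d-1)/2}e^{-2\eta s}\,\d s .$$
This is less than $1/2$ when $N\ge N_0(\eta)$. Hence $\Psi I\le1/2$ for large $\ell$ and $v$, and the left side of \eqref{renewal} is bounded in $x$.

\textbf{Step 4.} By subadditivity and the Harris inequality,
$$\big(\E e^{-\gamma\theta T_{N\ell}(0,x_*)}\big)^n\le\E e^{-\gamma\theta T_{N\ell}(0,nx_*)},\qquad n\ge1.$$
Use \eqref{renewal} with $x=nx_*$, take $n$-th roots and let $n\to\infty$. We obtain
$$\E e^{-\gamma\theta T_{N\ell}(0,x_*)}\le e^{-\gamma\eta(1-k\eps)\|x_*\|/\ell}.$$
Jensen's inequality with the power $1/(2(1-k\eps))\le1$ turns this into the inequality required by $\sH(N\ell,v/(1-k\eps))$.
\end{proof}

\begin{proposition}\label{prop:low}
There is $\kappa^*\in[0,\infty)$ with $\kappa^*\le\liminf_{L\to\infty}\chi(f(L))/\log L$ such that the following holds. For each $\beta>\kappa^*$ there is $c_\beta>0$ such that, for all large $\ell$,
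$$\P\big(V_\beta(\ell)\,T_\ell(0,x)\le\|x\|\big)\le e^{-c_\beta\|x\|/\ell}\qquad\text{for all }x\in\Z^d .$$
\end{proposition}

\begin{proof}
Let $\kappa^*$ be the infimum of $k/\log N$ over the choices of $\eta$ and $N$ allowed in Lemma \ref{lem:lowstep}. As $N\to\infty$, the number $S$ takes all large values and $\log S\sim\log N$. Hence $\kappa^*\le(1+12\eta)^{2d/(d+1)}\liminf_L\chi(f(L))/\log L$, and we let $\eta\to0$.

Given $\beta$, choose $\eta$ and $N$ with $k/\log N<\beta$, and take $\ell_0$ from Lemma \ref{lem:lowstep}. A union bound over self-avoiding paths gives, for $x\ne0$,
$$e^{\eta\|x\|/\ell_0}\,\E e^{-\eta v_0T_{\ell_0}(0,x)/\ell_0}\le\sum_{n\ge1}\Big(\frac{e^\eta\ell_0}{\eta v_0}\sum_zr(z)\Big)^n .$$
So $\sH(\ell_0,v_0)$ holds for large $v_0$, and then $\sH(\ell_j,v_j)$ holds for all $j$. Let $\ell_{j-1}<\ell\le\ell_j$, so that $T_\ell\ge T_{\ell_j}$. By \eqref{iterate}, there is $\delta>0$ such that $v_j\le(1-\delta)V_\beta(\ell)$ for large $j$. Markov's inequality gives the claim with $c_\beta=\eta\delta/N$.
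\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:kappa}]
Suppose that $\kappa^*<\beta<\beta'<\kappa_*$. Fix a large $\ell$ and let $|x|\to\infty$. Propositions \ref{prop:up} and \ref{prop:low} give
$$\frac{1-o(1)}{V_\beta(\ell)}\le\frac{\E T_\ell(0,x)}{\|x\|}\le\frac{1+o(1)}{V_{\beta'}(\ell)},$$
which is impossible. Thus
$$0<\kappa_*\le\kappa^*\le\liminf_{L\to\infty}\frac{\chi(f(L))}{\log L}\le\limsup_{L\to\infty}\frac{\chi(f(L))}{\log L}\le\kappa_* .$$
Since $\kappa^*<\infty$, the limit exists and $\kappa=\kappa_*=\kappa^*\in(0,\infty)$.
\end{proof}

\section{Almost sure convergence and upper deviation results}

In this section we write
$$v:=V_\kappa(t),\qquad\rho:=\rho(t)=tv,\qquad\ell:=\rho/(\log\log t)^2 .$$
For fixed $M,\delta>0$, let
$$\cG_t:=\big\{\,\big|vT_\ell(x,y)-\|y-x\|\big|\le\delta\rho\ \text{ for all }x,y\in(M\rho K)\cap\Z^d\,\big\}.$$
An edge $e=(x,y)$ is a \emph{big jump} if $x\in M\rho K$, $\|y-x\|>\ell$ and $\omega_e\le t$. Let $X_t$ be the number of big jumps. Constants may now depend on $M$ and $\delta$.

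\subsection{At most one big jump}

The next lemma is an exponential version of an argument of Aldous \cite{Al}.

\begin{lemma}\label{lem:conc}
Suppose that $\E T_{\ell'}(0,z)\le b$ whenever $\|z\|\le\ell'$. Then, for $\lambda>0$ and $x\in\Z^d$,
$$\E\exp\{(1-e^{-\lambda})T_{\ell'}(0,x)/b\}\le\exp\{\lambda\,\E T_{\ell'}(0,x)/b\}.$$
\end{lemma}

\begin{proof}
The sets $F_s:=\{y:T_{\ell'}(0,y)\le s\}$ form a non-explosive Markov chain. Let $q(F,y)$ be the rate at which $y$ is added to $F$. Starting from $F$, the mean time until $x$ is occupied is $H(F):=\E\min_{x'\in F}T_{\ell'}(x',x)$.

Put $\Delta(F,y):=H(F)-H(F\cup\{y\})$. If $q(F,y)>0$, the triangle inequality gives $0\le\Delta(F,y)\le b$. For $x\notin F$, first-step analysis gives $\sum_yq(F,y)\Delta(F,y)=1$. By concavity,
$$\sum_yq(F,y)\big(1-e^{-\lambda\Delta(F,y)/b}\big)\ge(1-e^{-\lambda})/b .$$
So $\exp\{((1-e^{-\lambda})s+\lambda H(F_s))/b\}$, stopped at $T_{\ell'}(0,x)$, is a non-negative local supermartingale. The claim follows from Fatou's lemma.
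\end{proof}

We can now show that, up to a negligible event, growth consists of deterministic motion and at most one big jump. This plays the role of \cite[Lemma 2.4]{LRSZ}.

\begin{lemma}\label{lem:one}
As $t\to\infty$,
$$\P(\cG_t^c)\le e^{-c(\log\log t)^2},\qquad\P(X_t\ge1)\le\frac{C(\log\log t)^{2d+2}}{v},\qquad\P(X_t\ge2)=o(1/v).$$
\end{lemma}

\begin{proof}
Let $\ell':=\rho/(\log t)^2\le\ell$. Both $V_\beta(\ell)/v$ and $V_\beta(\ell')/v$ tend to $(\beta/\kappa)^{(d+1)/2}$. Fix $\delta'>0$, and note that $\|y-x\|\le C\rho$ for $x,y\in M\rho K$.

Apply Proposition \ref{prop:up} with $\beta<\kappa$ close to $\kappa$. For large $t$ it gives $v\,\E T_{\ell'}(x,y)\le\|y-x\|+\delta'\rho/2$ for all these pairs. It also shows that Lemma \ref{lem:conc} applies with $b=3\ell'/v$. Taking $\lambda$ small and fixed, we get, for some $c'>0$,
$$\P\big(vT_{\ell'}(x,y)>\|y-x\|+\delta'\rho\big)\le e^{-c'\rho/\ell'}=e^{-c'(\log t)^2}.$$
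There are at most $C\rho^{2d}$ pairs, and $T_\ell\le T_{\ell'}$. So the upper bounds in $\cG_t$ hold with $\delta'$ in place of $\delta$, outside an event of probability at most $e^{-c'(\log t)^2/2}$.

For the lower bounds, take a Euclidean $\delta'\rho$-net of $(M\rho K)\cap\Z^d$ whose size is bounded in $t$. Apply Proposition \ref{prop:low} with $\beta>\kappa$ close to $\kappa$. For net points $x',y'$ it gives, for some $c''>0$,
$$\P\big(vT_\ell(x',y')<\|y'-x'\|-\delta'\rho\big)\le e^{-c''\rho/\ell}=e^{-c''(\log\log t)^2},$$
because this event is empty unless $\|y'-x'\|>\delta'\rho$. For general $x,y$, choose nearby net points and use
$$T_\ell(x,y)\ge T_\ell(x',y')-T_\ell(x',x)-T_\ell(y,y').$$
Outside the exceptional events, this gives $vT_\ell(x,y)\ge\|y-x\|-C\delta'\rho$. Taking $\delta'$ small proves the first estimate.

Finally, $\E X_t\le C\rho^dt\,\ell^{-d-1}=C(\log\log t)^{2d+2}/v$. Since $X_t$ is a sum of independent indicators, $\P(X_t\ge2)\le(\E X_t)^2=o(1/v)$.
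\end{proof}

\subsection{Proofs of Theorems \ref{thm:shape} and \ref{thm:ld}}

\begin{proof}[Proof of Theorem \ref{thm:shape}]
Take $M=3$. The first inclusion in \eqref{shape} holds on $\cG_t$. For large $t$, the second holds on $\cG_t\cap\{X_t=0\}$. To see this, suppose that a path from $0$ with $W\le t$ leaves $(1+\delta)\rho K$, and let $z$ be its first site outside. Up to $z$ it uses only edges of length at most $\ell$. So $z\in3\rho K$ and $vT_\ell(0,z)\ge\|z\|-\delta\rho>\rho$, a contradiction. By Lemma \ref{lem:one}, \eqref{shape} therefore holds with probability tending to $1$.

Let $t_n:=(1+\delta)^n$. By Lemma \ref{lem:one}, $\P(\cG_{t_n}^c)$ is summable for every $d$. Moreover,
$$\P(X_{t_n}\ge1)\le C(\log n)^{2d+2}n^{-(d+1)/2},$$
which is summable for $d\ge2$. The sets $B_t$ increase, $\rho(t_{n+1})/\rho(t_n)\to1+\delta$, and $\delta$ is arbitrary. So the Borel--Cantelli lemma gives the almost sure inclusions in (1) and (2). For $d\ge2$ they imply $\rho(T(0,x))\sim\|x\|$, which is the limit in (1).

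It remains to treat the upper limit for $d=1$. Now let $t_n:=4^n$ and fix $\Lambda>1$. Consider the event that some edge $e=(x,y)$ satisfies
$$\|x\|\le\rho(t_n)/2,\qquad\Lambda\rho(t_n)<\|y-x\|\le2\Lambda\rho(t_n),\qquad\omega_e\le t_n .$$
These events depend on disjoint sets of edges, and their probabilities are at least $c(\Lambda)/n$ for large $n$. So almost surely infinitely many of them occur. For large $n$ we have $x\in B_{t_n}$ by the first inclusion, and hence $R_{2t_n}\ge(\Lambda-C)\rho(t_n)$, where $C$ depends only on $K$. Since $\Lambda$ is arbitrary, (2) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ld}]
For $0<s<\Lambda$, let $\cN_s$ be the number of edges $e=(x,y)$ with
$$\|x\|+v\omega_e+(\Lambda\rho-\|y\|)^+\le s\rho .$$
Such an edge has $\|x\|\le s\rho$ and $\|y-x\|\ge(\Lambda-s)\rho$. Since the weights are independent and exponential, a Riemann sum approximation gives
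\begin{equation}\label{Ns}
-\log\P(\cN_s=0)=t\sum_{x\ne y}r(y-x)\Big(s-\frac{\|x\|}\rho-\Big(\Lambda-\frac{\|y\|}\rho\Big)^+\Big)^+\sim\frac{\mathcal I(s)}v,
\end{equation}
where
$$\mathcal I(s):=\int_{\R^d}\int_{\R^d}\big(s-\|x\|-(\Lambda-\|y\|)^+\big)^+\tilde r(y-x)\,\d x\,\d y .$$
The function $\mathcal I$ is positive, finite and continuous on $(0,\Lambda)$.

Take $M=\Lambda+1$ and $0<\delta<\min\{1,\Lambda-1\}/4$. We claim that for large $t$, on $\cG_t\cap\{X_t\le1\}$,
\begin{equation}\label{sandwich}
\cN_{1-3\delta}\ge1\quad\Longrightarrow\quad R_t>\Lambda\rho\quad\Longrightarrow\quad\cN_{1+2\delta}\ge1 .
\end{equation}

Let $e=(x,y)$ be counted by $\cN_{1-3\delta}$. If $\|y\|>\Lambda\rho$, then $y\in B_t$ and we are done. Otherwise, choose a site $z\in M\rho K$ with $\|z\|>\Lambda\rho$ and $\|z-y\|\le\Lambda\rho-\|y\|+C$. Then
$$vT(0,z)\le vT_\ell(0,x)+v\omega_e+vT_\ell(y,z)\le(1-\delta)\rho+C\le\rho .$$
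This proves the first implication.

Now suppose that $R_t>\Lambda\rho$. Take a self-avoiding path from $0$ with $W\le t$, stopped at its first site $z$ outside $\Lambda\rho K$. Each of its edges of length greater than $\ell$ is a big jump. There is at least one such edge, for otherwise $z\in M\rho K$ and $vW\ge vT_\ell(0,z)>(\Lambda-\delta)\rho>\rho$. So there is exactly one, say $e=(x,y)$. The part of the path before $e$ takes time at least $(\|x\|-\delta\rho)/v$. The part after $e$ takes time at least $((\Lambda\rho-\|y\|)^+-\delta\rho)/v$. Indeed, this is trivial if $y=z$, and otherwise $y,z\in M\rho K$ and $\|z-y\|\ge\Lambda\rho-\|y\|$. Hence $e$ is counted by $\cN_{1+2\delta}$, and \eqref{sandwich} is proved.

By Lemma \ref{lem:one}, the complement of $\cG_t\cap\{X_t\le1\}$ has probability $o(1/v)$. By \eqref{Ns} and \eqref{sandwich}, every limit point of $v\,\P(R_t>\Lambda\rho)$ thus lies between $\mathcal I(1-3\delta)$ and $\mathcal I(1+2\delta)$. Let $\delta\to0$.
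\end{proof}

\section{Appendix}

Here we justify the definition of $K$ and prove Lemma \ref{lem:geo}. The following result is due to Chou and Wang \cite{CW}.

\begin{theorem}
Let $d\ge2$, $q>d$ and $\alpha\in(0,1)$, and let $F\in C^\alpha(\Sp)$ be positive. There is a unique positive function $h\in C^{2,\alpha}(\Sp)$ such that $\nabla^2h+h\,{\rm Id}$ is positive definite and $\det(\nabla^2h+h\,{\rm Id})=Fh^{q-1}$.
\end{theorem}

Since $A$ is positive and $C^1$ on $\Sp$, the theorem applies with $q=d+2$ and $F=A^{-2}$. By \cite[Section 2.5]{Sch}, $h$ is the support function of a convex body $K$ whose boundary is $C^2$ with positive curvature. The Gauss curvature at the point with outer normal $\nu$ is $1/\det(\nabla^2h+h\,{\rm Id})(\nu)$. As $h>0$, the origin is an interior point of $K$, and $\|\cdot\|$ is $C^2$ away from the origin.

\begin{proof}[Proof of Lemma \ref{lem:geo}]
Let $\nu$ be the outer unit normal at $u$, so that $u\cdot\nu=h(\nu)$ and $p=\nu/h(\nu)$. If $d=1$, then $J=h(\nu)=A(\nu)$ and $A(p)=1/h(\nu)$. Also $Q_\eps(s)=0$ for $s\ge0$, and $Q_\eps(s)\ge|s|/\eps$ for $s<0$. So we may assume that $d\ge2$.

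Let $\mathsf M$ be the Hessian of $\|\cdot\|$ at $u$, restricted as a quadratic form to $\nu^\perp$. It equals the second fundamental form of $\partial K$ multiplied by $|p|=1/h(\nu)$. So $\mathsf M$ is positive definite, uniformly in $u$, and \eqref{MA} gives
$$\det\mathsf M=h(\nu)^{-(d-1)}\,\frac{A(\nu)^2}{h(\nu)^{d+1}}=\frac{A(\nu)^2}{h(\nu)^{2d}} .$$
Let $P$ be an isometry of $\R^{d-1}$ onto $\nu^\perp$ followed by $\mathsf M^{-1/2}$. Since $A$ is homogeneous of degree $d+1$,
$$J=h(\nu)(\det\mathsf M)^{-1/2}=\frac{h(\nu)^{d+1}}{A(\nu)}=\frac1{A(p)} .$$
The uniform bounds in (1) follow from compactness.

Taylor's formula gives $\|u+P\xi\|=1+|\xi|^2/2+o(|\xi|^2)$ as $\xi\to0$, uniformly in $u$. By homogeneity, this proves (2).

The bound $Q_\eps\ge s^-/\eps$ holds because $\|su+\sqrt\eps P\xi\|\ge s^+$. By strict convexity of $K$, the function $Q_1$ vanishes only on the ray $\{s\ge0,\ \xi=0\}$. On the set $|s|+|\xi|=1$, use the Taylor expansion near $(1,0)$ and compactness elsewhere. By homogeneity, this gives $Q_1(s,\xi)\ge c|\xi|^2/(|s|+|\xi|)$, uniformly in $u$. Hence, for $\eps\le1$,
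$$Q_\eps(s,\xi)=\eps^{-1}Q_1(s,\sqrt\eps\,\xi)\ge\frac{c|\xi|^2}{|s|+|\xi|}\ge c(|\xi|-|s|),$$
which proves (3).
\end{proof}

\end{document}
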